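\documentclass{amsart}
\usepackage{amssymb,enumerate}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{hyp}[equation]{Hypothesis}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cind}{c-Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator*{\Av}{Av}
\newcommand{\Rep}{\mathcal{R}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
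\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}

\begin{document}

\title{Characters in Bernstein blocks: reduction to depth zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a $p$-adic field, with $p$
large. Every Bernstein block of $G$ is equivalent to a depth-zero block of a
twisted Levi subgroup $G^0$. We determine the effect of this reduction on
Harish-Chandra characters. For every irreducible representation of $G$, we
give a closed formula for its character, valid at every regular semisimple
element, in terms of the character of the corresponding representation of
$G^0$ and the character of a Weil representation. As a consequence, stability
of a linear combination of characters, and its transfer between inner forms,
follow from the same properties in depth zero.
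\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem}
Let $F$ be a finite extension of $\mathbb{Q}_p$ and $G$ a connected reductive
$F$-group. The category $\Rep(G)$ of smooth complex representations of $G(F)$
is the product of its Bernstein blocks. Adler and Mishra \cite{AM} set out to
understand a block by identifying it with a depth-zero block of a twisted Levi
subgroup $G^0$. They did so for the centers of regular blocks, and in several
cases for the blocks themselves. For tame groups, the equivalence of
categories has since been established by Adler, Fintzen, Mishra and Ohara
\cite{AFMO}, and with integral coefficients by Dat and Fintzen \cite{DF}.

Thus an irreducible representation $\pi$ of $G$ has a partner $\pi^0$ on $G^0$
which, up to twisting by a character, has depth zero. An equivalence of
categories does not tell us how the characters $\Theta_\pi$ and
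$\Theta_{\pi^0}$ are related. But $L$-packets are characterized by identities
among characters, so this relation is needed before the local Langlands
correspondence can be reduced to depth zero.

For supercuspidal $\pi$ the relation is known, through work of Adler and Spice
\cite{AS}, DeBacker and Spice \cite{DS}, Spice \cite{Sp1,Sp2}, and Fintzen,
Kaletha and Spice \cite{FKS}. For general $\pi$, Kim and Murnaghan \cite{KM}
showed that $\Theta_\pi$ has an expansion near the identity in terms of
non-nilpotent orbits, and they studied its coefficients in the presence of
Hecke algebra isomorphisms. Spice \cite{Sp1} proved that such expansions exist
about other semisimple elements, and computed them for supercuspidal $\pi$.

In this paper we compute $\Theta_\pi$ from $\Theta_{\pi^0}$ for all $\pi$ and
at all regular semisimple elements. We assume throughout that $p$ is large
compared with $\dim G$ and the ramification degree of $F$ (Hypothesis
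\ref{hyp:p}).

\subsection{Character formula}
Identify the Lie algebra $\fg$ with its dual. Call a semisimple element
$\Gamma\in\fg$ \emph{polar} if all nonzero eigenvalues of $\ad\Gamma$ have
negative valuation. Its centralizer $G^0=G_\Gamma$ is a twisted Levi subgroup,
and $V=[\Gamma,\fg]$ is a symplectic space. In \S\ref{sec:reduction} we
decompose $\Rep(G)$ into factors $\Rep(G)_\Gamma$, each a product of Bernstein
blocks, and construct equivalences
\[
R_\Gamma\colon\Rep(G)_\Gamma\overset{\sim}{\longrightarrow}\Rep(G^0)_\Gamma .
\]
The target is the depth-zero category of $G^0$, twisted by a character.

Every regular semisimple element of $G$ is uniquely a product $se^Y$, where
$s$ is $\varpi$-semisimple in the sense of \S\ref{sec:notation} and $Y$ is a
topologically nilpotent element commuting with $s$. Let $H$ be the connected
centralizer of $s$. If $\Gamma\in\fh$, put $H^0=H\cap G_\Gamma$. By the
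depth-zero theory (Theorem \ref{thm:AK}), there are constants
$c_{\cO}(\pi,\Gamma,s)$ such that
\begin{equation}\label{eq:intro0}
\Theta_{R_\Gamma\pi}(se^Y)=\sum_{\cO}c_{\cO}(\pi,\Gamma,s)\,
\hat\mu^{H^0}_{\Gamma+\cO}(Y)
\end{equation}
for all regular, topologically nilpotent $Y\in\fh^0$. Here $\cO$ runs over the
nilpotent orbits in $\fh^0$, and $\hat\mu$ denotes the Fourier transform of an
orbital integral.

\begin{thm}\label{thm:main}
Let $\pi\in\Rep(G)_\Gamma$ have finite length. For every regular semisimple
element $se^Y$ of $G$,
\[
\Theta_\pi(se^Y)=\sum_{\Gamma'}\Phi_{\Gamma'}(s)\sum_{\cO}
c_{\cO}(\pi,\Gamma',s)\,\hat\mu^{H}_{\Gamma'+\cO}(Y).
\]
Here $\Gamma'$ runs over the $H$-orbits of $G$-conjugates of $\Gamma$ that lie
in $\fh$, and $\Phi_{\Gamma'}(s)$ is the value at $s$ of the character of the
Weil representation of $(s-1)[\Gamma',\fg]$.
\end{thm}

The factor $\Phi$ is given explicitly in \eqref{eq:Phi}, and the measures are
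fixed in \eqref{eq:Ind}. No compactness condition is imposed on $s$, and no
cuspidality or regularity condition on $\pi$.

The existence of equivalences like $R_\Gamma$ is not new. Ours uses Yu's groups
\cite{Yu} and, as in \cite{DF}, coefficient systems on the building. We give
the construction in full because the formula depends on its normalization,
which we take from the Weil representation of $V$ over $F$. That idea goes
back to Duflo's orbit method \cite{Duf}; see also the recent construction of
types by Fintzen and Kaletha \cite{FK}. We have not compared our normalization
with those of \cite{AFMO,DF,FKS}.

The proof of Theorem \ref{thm:main} does not integrate matrix coefficients.
The equivalence and a theorem on $K_0$ show that, on the compact elements, an
invariant distribution is determined by its values on a small explicit family
of test functions. We evaluate both sides on that family, and then treat the
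remaining elements with Jacquet modules.

\subsection{Consequences for stability}
Write $e(G)$ for the Kottwitz sign. Let $G'$ be an inner twist of $G$, possibly
$G$ itself, and use the twist to identify the two groups over $\bar F$. Let
$\cC$ be the $G(\bar F)$-orbit of a polar element.

\begin{thm}\label{thm:stable}
Let $\pi$ and $\pi'$ be virtual representations of $G$ and $G'$ whose
constituents lie in the factors attached to rational points of $\cC$. Consider
the numbers
\[
e(G_\Gamma)\,\Theta_{R_\Gamma\pi}(\delta)\quad(\Gamma\in\cC\cap\fg),
\qquad
e(G'_\Gamma)\,\Theta_{R_\Gamma\pi'}(\delta)\quad(\Gamma\in\cC\cap\fg'),
\]
for $\delta$ strongly regular in the centralizer of $\Gamma$. Suppose that they
depend only on the $G(\bar F)$-conjugacy class of the pair $(\Gamma,\delta)$.
Then
\[
e(G)\,\Theta_\pi(\gamma)=e(G')\,\Theta_{\pi'}(\gamma')
\]
whenever $\gamma\in G$ and $\gamma'\in G'$ are strongly regular and stably
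conjugate. In particular, $\Theta_\pi$ is stable.
\end{thm}

The centralizers of the rational points of $\cC$ are inner forms of one
another, and the hypothesis says that the depth-zero characters are stable and
are transfers of one another. So the stability of a proposed $L$-packet or
Arthur packet of any depth can be checked in depth zero. For packets of regular
and non-singular supercuspidal representations, stability was proved in
\cite{DS,FKS}. Corollary \ref{cor:packets} gives, unconditionally and for every
$G$, stable characters that are in general not supercuspidal.

We do not treat small $p$, or endoscopic groups other than inner forms.

\section{Notation}\label{sec:notation}

Fix a uniformizer $\varpi$ of $F$, with $\val(\varpi)=1$, and put
$e_F=\val(p)$. Let $\psi$ be a character of $F$ that is trivial on the prime
ideal $\fp$ but not on the ring of integers. We use the same letter for an
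$F$-group and its group of $F$-points, and write $gX$ for the adjoint action.
Let $\BB(G)$ be the enlarged building, $A_G$ the maximal split central torus,
and $\fa_G=X_*(A_G)\otimes\mathbb{R}$. The Moy--Prasad filtrations are
$G_{x,r}$ and $\fg_{x,r}$. We write $G_{0+}=\bigcup_xG_{x,0+}$ and
$\fg_{0+}=\bigcup_x\fg_{x,0+}$. The stabilizer of $x+\fa_G$ in $G$ is
$G_{[x]}$. The symbol $\Av$ denotes the average over a compact group or coset.

\begin{hyp}\label{hyp:p}
The following hold for $G$, its inner forms, and their connected reductive
$F$-subgroups of maximal rank.
\begin{enumerate}[(a)]
\item We have $p>e_F\dim G+3$, the order of the Weyl group is prime to $p$, and
all $F$-tori split over tame extensions.
\item The index of $\varpi^{X_*(A_G)}G_{x,0}$ in $G_{[x]}$ is prime to $p$.
\item The exponential is an equivariant homeomorphism $\fg_{0+}\to G_{0+}$. It
respects the Moy--Prasad filtrations and satisfies the Campbell--Hausdorff
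formula on each $\fg_{x,0+}$.
\item There is an invariant symmetric form $B$ on $\fg$, compatible with inner
twisting and with restriction to these subgroups, such that $\fg_{x,r}$ and
$\fg_{x,(-r)+}$ are dual lattices for $\psi\circ B$.
\item The hypotheses of \cite{AK} hold.
\end{enumerate}
\end{hyp}

These conditions hold once $p/e_F$ exceeds a bound depending only on $\dim G$;
for (c), see \cite[Appendix B]{DR}.

\begin{lem}\label{lem:exp}
Let $\fj\subset\fg_{x,0+}$ be a lattice closed under brackets, and $\fl$ a
lattice in $\fg$ with $[\fj,\fl]\subset\fl$.
\begin{enumerate}[(a)]
\item The set $\exp\fj$ is a group. The map $\exp$ preserves Haar measures and
takes cosets of an open ideal to cosets. If $\fj=\fj_1+\fj_2$ for closed
subalgebras $\fj_i$, then $\exp\fj=\exp\fj_1\cdot\exp\fj_2$.
\item If $[\fj,[\fj,\fj]]\subset\fl$, then
$\log(e^Xe^Y)\equiv X+Y+\frac12[X,Y]\pmod{\fl}$ for $X,Y\in\fj$.
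\item If $W\in\fg$ and $[\fj,W]\subset\fl$, then $\exp\fj$ preserves $W+\fl$.
\end{enumerate}
\end{lem}

\begin{proof}
Long products of elements of $\ad\fj$ tend to zero. So they act nilpotently on
$\fl/\varpi\fl$, and $(\ad\fj)^{\dim G}\fl\subset\varpi\fl$. The denominators
in degree $k$ of the Campbell--Hausdorff and exponential series have valuation
at most $e_F\lfloor(k-1)/(p-1)\rfloor$, so they are absorbed by Hypothesis
\ref{hyp:p}(a). This gives everything except the product decomposition, which
follows by comparing volumes.
\end{proof}

Call $s\in G$ \emph{$\varpi$-semisimple} if $s^n=\lambda(\varpi)$ for some
$F$-cocharacter $\lambda$ and some $n\ge1$ prime to $p$. For a maximal
$F$-torus $T$, the group $T/\varpi^{X_*(A_T)}$ is the product of $T_{0+}$ and a
finite group of order prime to $p$. Hence every semisimple element is uniquely
$se^Y$, with $s$ being $\varpi$-semisimple, $Y\in\fh_{0+}$, and $H$ the
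connected centralizer of $s$. This decomposition is compatible with conjugacy
over $\bar F$. The element $se^Y$ is regular in $G$ if and only if $Y$ is
regular in $\fh$.

For a distribution $T$ on $\fg$, we write
$\hat T(Y)=\int\psi(B(X,Y))\,dT(X)$ in the sense of generalized functions. If
$T$ is a linear combination of orbital integrals, then $\hat T$ is a locally
integrable function, locally constant on the regular semisimple set. The same
is true of the character of a representation of finite length \cite{HC}.

\section{Review of depth-zero representations}

Let $G^0$ be a reductive group satisfying Hypothesis \ref{hyp:p}, and let
$\Gamma$ be central in $\fg^0$. Then $\theta(e^Z)=\psi(B(\Gamma,Z))$ defines a
character of each $G^0_{x,0+}$. These characters are restrictions of one
character $\phi$ of $G^0$, pulled back from the torus
$G^0/G^0_{\mathrm{der}}$. Let $\Rep(G^0)_\Gamma$ be the twist by $\phi$ of the
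category of depth-zero representations. For $\pi^0$ in it, let $\pi^0_x$ be the
$\theta$-eigenspace of $G^0_{x,0+}$. It depends only on the facet $\sigma$
containing $x$, so we also write $\pi^0_\sigma$.

\begin{thm}[\cite{Lan}, extending work of H.~Wang]\label{thm:coef}
The functor $\pi^0\mapsto(\pi^0_\sigma)_\sigma$ is an equivalence from
$\Rep(G^0)_\Gamma$ to the category of $G^0$-equivariant coefficient systems
$(E_\sigma)$ on the facets of $\BB(G^0)$ with the following property. Each
$G^0_{\sigma,0+}$ acts on $E_\sigma$ by $\theta$, and for
$\tau\subset\bar\sigma$ the map $E_\sigma\to E_\tau$ is an isomorphism onto the
$\theta$-eigenspace of $G^0_{\sigma,0+}$.
\end{thm}

Suppose that $\pi^0$ has finite length, and that $f$ is supported in an open
subgroup that is compact modulo the center. By
\cite[Theorem 2.4 and Proposition 4.1]{MS},
\begin{equation}\label{eq:MS}
\tr\pi^0(f)=\sum_{\sigma\subset\Sigma}(-1)^{\dim\sigma}
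\int_{\{g:\,g\sigma=\sigma\}}f(g)\,\epsilon_\sigma(g)
\tr(g\mid\pi^0_\sigma)\,dg .
\end{equation}
Here $\Sigma$ is any sufficiently large finite convex subcomplex of the reduced
building that is stable under the subgroup, and $\epsilon_\sigma$ is the
orientation character.

Now let $s^n=\lambda(\varpi)$ as in \S\ref{sec:notation}, for any of our
groups. Let $M$ be the centralizer of $\lambda$, and $N$ the unipotent radical
contracted by $\lambda(\varpi)$. Casselman's theorem \cite{Cas} says that
\begin{equation}\label{eq:Cas}
\Theta_\pi(se^Y)=\Theta_{\pi_N}(se^Y)
\end{equation}
for regular $se^Y$, where $\pi_N$ is the unnormalized Jacquet module.

\begin{thm}[\cite{DeB}, {\cite[\S12]{AK}}]\label{thm:AK}
Let $\pi^0\in\Rep(G^0)_\Gamma$ have finite length. Let $s\in G^0$ be
$\varpi$-semisimple, with connected centralizer $H^0$. There is a unique linear
combination $T(\pi^0,s)$ of invariant measures on the sets $\Gamma+\cO$, for
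$\cO$ a nilpotent orbit in $\fh^0$, such that
\[
\Theta_{\pi^0}(se^Y)=\widehat{T(\pi^0,s)}(Y)
\qquad\text{for all regular }Y\in\fh^0_{0+}.
\]
\end{thm}

If $s$ is compact modulo the center, then the nonzero eigenvalues of $s-1$ on
$\fg^0$ are units, and so the range of validity in \cite{AK} is all of
$\fh^0_{0+}$. The general case follows from \eqref{eq:Cas}.

\begin{thm}[\cite{Dat}, \cite{BL}]\label{thm:K0}
Let $\bar G^0$ be a locally profinite group whose quotient by a compact normal
subgroup is a reductive $p$-adic group. In the Grothendieck group of finitely
generated projective smooth representations of $\bar G^0$, every class is a
rational linear combination of representations compactly induced from compact
open subgroups.
\end{thm}

\section{Polar elements and the Weil representation}

\subsection{Polar elements}
The results of this subsection and the next are variants of lemmas in
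\cite{KM,Yu}. Call $X\in\fg$ \emph{integral} if its eigenvalues in every
algebraic representation are integral. For polar $\Gamma$, let $D_\Gamma$ be
the set of integral elements of the Lie algebra $\fg_\Gamma$ of $G_\Gamma$.

\begin{lem}\label{lem:polar}
\begin{enumerate}[(a)]
\item Every $X\in\fg$ lies in some $\Gamma+D_\Gamma$. One can take $\Gamma$ in
any Cartan subalgebra containing the semisimple part $X_s$.
\item If $\Gamma+D_\Gamma$ meets $\Gamma'+D_{\Gamma'}$, then the two sets are
equal and $G_\Gamma=G_{\Gamma'}$. If moreover $\Gamma$ and $\Gamma'$ are
conjugate over $\bar F$, then $\Gamma=\Gamma'$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $X_s\in\ft$. Let $\Gamma$ be the average of $X_s$ over the group
generated by the reflections in the roots $\alpha$ with $\alpha(X_s)$ integral.
This group has order prime to $p$, so $X_s-\Gamma$ is integral. These roots
vanish on $\Gamma$, and the other roots are not integral on $\Gamma$. So
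$\Gamma$ is polar and $X\in\Gamma+D_\Gamma$.

(b) If $X\in\Gamma+D_\Gamma$, then $\fg_\Gamma$ is the sum of the generalized
eigenspaces of $\ad X$ with integral eigenvalues. So $\fg_\Gamma=\fg_{\Gamma'}$,
and $\Gamma-\Gamma'$ is integral and central in this algebra. This proves the
first claim. If the two elements are conjugate, then $\Gamma'=w\Gamma$ for some
$w$ in the absolute Weyl group of a Cartan subalgebra of $\fg_\Gamma$. The
average $\Gamma''$ of $\Gamma$ over $\langle w\rangle$ differs from $\Gamma$ by
an integral element. Its stabilizer is generated by reflections in roots
vanishing on $\Gamma''$. Such roots are integral on $\Gamma$, hence vanish on
it. Thus $w\Gamma=\Gamma$.
\end{proof}

The sets $G(\Gamma+D_\Gamma)$ therefore partition $\fg$. Fix a $G$-stable set
$\PP$ of polar elements, containing exactly one $G$-orbit of elements $\Gamma$
for each part. By (b), we may arrange that $\PP$ contains all rational points
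of any given geometric orbit of a polar element. The lemma also shows that
$\PP\cap\fh$ is such a set for $H$, whenever $H\subset G$ is connected
reductive of maximal rank.

Fix a polar element $\Gamma$, and put
\[
G^0=G_\Gamma,\qquad V=[\Gamma,\fg],\qquad a=\ad\Gamma|_V,\qquad
\langle v,w\rangle=B(av,w)=B(\Gamma,[v,w]).
\]
Then $\fg=\fg^0\oplus V$, and $V$ is symplectic. Give $V$ the measure that is
self-dual for $\psi(\langle\,,\rangle)$. It determines an invariant measure on
$G/G^0$.

By Lemma \ref{lem:polar}, the map
$G\times^{G^0}(\Gamma+D_\Gamma)\to\fg$ is injective. Its Jacobian has constant
absolute value $|\det a|$. Its image is open, and is closed because the images
partition $\fg$. For an invariant distribution $T$ on $\fg^0$ supported in
$\Gamma+D_\Gamma$, put
\begin{equation}\label{eq:Ind}
(\Ind T)(f)=\int_{G/G^0}T\bigl(X\mapsto f(gX)\bigr)\,dg .
\end{equation}
We normalize orbital integrals by
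$\mu^G_{\Gamma+\cO}=\Ind\mu^{G^0}_{\Gamma+\cO}$.

\subsection{Lattices}
For $r>0$, let $V(r)$ be the sum of the eigenspaces of $a$ whose eigenvalues
have valuation $-r$. We regard $\BB(G^0)$ as a subset of $\BB(G)$. For
$x\in\BB(G^0)$, the filtration $\fg_{x,t}$ is compatible with the decomposition
$\fg=\fg^0\oplus\bigoplus_rV(r)$, and $aV(r)_{x,t}=V(r)_{x,t-r}$. Put
\begin{gather*}
\Lambda_x=\bigoplus_rV(r)_{x,r/2},\qquad
\Lambda_x^+=\bigoplus_rV(r)_{x,(r/2)+},\qquad
d_x=[\Lambda_x:\Lambda_x^+]^{1/2},\\
\fj_x=\fg^0_{x,0+}\oplus\Lambda_x,\qquad
\fj_x^+=\fg^0_{x,0+}\oplus\Lambda_x^+,\qquad
\fk_x=\fg^0_{x,0}\oplus a\Lambda_x .
\end{gather*}
The lattices $\Lambda_x$ and $\Lambda_x^+$ are dual for
$\psi(\langle\,,\rangle)$, so $\vol\Lambda_x=d_x$. The lattices $\fj_x^+$ and
$\fk_x$ are dual for $\psi\circ B$. Since $[V(r),V(r')]$ lies in the sum of
$\fg^0$ and the $V(r'')$ with $r''\le\max(r,r')$, we have
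\begin{equation}\label{eq:brackets}
[\fj_x,\fj_x]\subset\fj_x^+,\qquad
B(\Gamma,[\fj_x,\fj_x^+])\subset\fp .
\end{equation}
Write $J_x=\exp\fj_x$ and $J_x^+=\exp\fj_x^+$. These are Yu's groups, and
$J_x\cap G^0=G^0_{x,0+}$.

The lattices above are constant on the cells of a locally finite,
$G^0$-invariant polyhedral subdivision of $\BB(G^0)$. We say that $y$ is
\emph{near} $x$ if $x$ lies in the closure of the cell of $y$. In that case
\[
\Lambda_x^+\subset\Lambda_y^+\subset\Lambda_y\subset\Lambda_x,\qquad
\fg^0_{x,0+}\subset\fg^0_{y,0+}\subset\fg^0_{y,0}\subset\fg^0_{x,0}.
\]

\begin{lem}\label{lem:hensel}
Let $y$ be near $x$, let $X\in\fg^0_{x,0}$, and put
$C=\Gamma+X+\fg^0_{y,0}$. Then $\Gamma+X+\fk_y$ is the union of the conjugates
of $C$ under $J_x\cap J_y$. Moreover, for $T$ as in \eqref{eq:Ind},
\[
(\Ind T)(\Gamma+X+\fk_y)=d_y\,T(C).
\]
\end{lem}

\begin{proof}
Put $I=J_x\cap J_y=\exp\mathfrak{i}$, where
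$\mathfrak{i}=\fg^0_{x,0+}\oplus\Lambda_y$. The lattice $\fk_y$ is stable under
$\ad\mathfrak{i}$ and contains $[\mathfrak{i},\Gamma]$. It also contains
$[\mathfrak{i},X]$, because $[\mathfrak{i},X]\subset\fj_x$, and
$\fj_x\subset\fg_{x,0+}$ pairs trivially with $\fj_y^+\subset\fg_{x,0}$. So $I$
preserves $\Gamma+X+\fk_y$ by Lemma \ref{lem:exp}(c). Likewise
$I\cap G^0=G^0_{x,0+}$ preserves $C$.

The image of $I\times^{I\cap G^0}C$ in $\fg$ is thus a compact open subset of
$\Gamma+X+\fk_y$. Its volume is
$|\det a|\vol(\Lambda_y)\vol(\fg^0_{y,0})=\vol(\fk_y)$, so it is the whole
coset. The last claim follows, since $IG^0/G^0$ has volume
$\vol\Lambda_y=d_y$.
\end{proof}

\subsection{The Weil representation}
Let $(\omega,\cS)$ be the Heisenberg representation of $V$, so that
$\omega(v)\omega(w)=\psi(\frac12\langle v,w\rangle)\omega(v+w)$. Let
$\cS_x\subset\cS$ be the subspace fixed by $\omega(\Lambda_x^+)$, and $p_x$ the
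orthogonal projection onto it. The space $\cS_x$ has dimension $d_x$ and is
irreducible under $\omega(\Lambda_x)$.

The algebra $A=F[a]$ is \'etale, and the adjoint involution of $B$ sends $a$ to
$-a$. So $A=\prod E_i$, where $E_i$ is quadratic \'etale over its fixed field
$F_i$, and $B|_V$ is the trace of a Hermitian form on the $A$-module $V$. Its
unitary group $U\subset\mathrm{Sp}(V)$ contains the image of $G^0$.

Choose a tamely ramified unitary character $\chi$ of $A^\times$ whose
restriction to each $F_i^\times$ is the sign character of $E_i/F_i$. We make
this choice once and for all on each factor, depending only on the minimal
polynomial of $a$ on that factor. Let $\gamma_\psi(V)$ be the Weil index of
$v\mapsto\psi(B(v,v))$. For $g\in U$ with $g-1$ invertible, put
$C_g=(g+1)(g-1)^{-1}$ and
\begin{equation}\label{eq:Phi}
\Phi(g)=\gamma_\psi(V)^{-1}\,
\chi\Bigl(\det\nolimits_A\frac{g-1}{2a}\Bigr)\,
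\bigl|\det\nolimits_F(g-1)\bigr|^{-1/2}.
\end{equation}
The same formula defines $\Phi(g\mid V')$ for any nondegenerate $g$-stable
$A$-submodule $V'$ on which $g-1$ is invertible. For semisimple $s\in G^0$ we
put $\Phi_\Gamma(s)=\Phi(s\mid(s-1)V)$.

\begin{prop}\label{prop:weil}
There is a unitary representation $\omega$ of $U$ on $\cS$ such that
$\omega(g)\omega(v)\omega(g)^{-1}=\omega(gv)$ and, when $g-1$ is invertible,
\[
\omega(g)=\Phi(g)\int_V\psi\bigl(\tfrac14\langle C_gv,v\rangle\bigr)
\,\omega(v)\,dv .
\]
\end{prop}

This is a form of Kudla's splitting \cite{Kud}. We check it in the
normalization that we need.

\begin{proof}
Let $\Omega(g)$ be the integral multiplied by $|\det(g-1)|^{-1/2}$. It is a
unitary operator with the required conjugation property. If $g-1$, $h-1$ and
$gh-1$ are invertible, then $\Omega(g)\Omega(h)$ is $\Omega(gh)$ times the Weil
index of $v\mapsto\psi(\frac14B(bv,v))$, where $b=a(C_g+C_h)$; see
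\cite{Howe,Tho}.

The Weil index of the trace of a Hermitian form changes by the sign character
of its discriminant. So this index is $\gamma_\psi(V)\chi(\det_Ab)$. Now
\[
b=2a\,(g-1)^{-1}(gh-1)(h-1)^{-1},
\]
and hence $\omega(g)\omega(h)=\omega(gh)$ for such $g$ and $h$. A generically
multiplicative map extends uniquely to a homomorphism \cite[\S42]{Weil}.
\end{proof}

From the formulas, $\omega$ and $\Phi$ are multiplicative with respect to
orthogonal direct sums of $A$-modules.

\begin{lem}\label{lem:weil}
Let $g\in U$, with $g-1$ invertible.
\begin{enumerate}[(a)]
\item If $C_g\Lambda_x^+\subset\Lambda_x^+$, then $\tr(\omega(g)p_x)=\Phi(g)$.
\item Suppose that no eigenvalue of $g$ is congruent to $1$, and that $u\in U$
is topologically unipotent and commutes with $g$. Then $\Phi(gu)=\Phi(g)$.
\item The group $G^0_{x,0+}$ acts trivially on $\cS_x$.
\end{enumerate}
\end{lem}

\begin{proof}
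(a) We have $p_x=\Av_{v\in\Lambda_x^+}\omega(v)$. The trace of
$\int f(v)\omega(v)\,dv$ is $f(0)$, and
$\psi(\frac14\langle C_gv,v\rangle)=1$ on $\Lambda_x^+$.

(b) The eigenvalues of $(gu-1)(g-1)^{-1}$ are congruent to $1$, and $\chi$ is
tame.

(c) An element $u\in G^0_{x,0+}$ acts trivially on $\Lambda_x/\Lambda_x^+$, so
it acts on $\cS_x$ by a scalar. By (a) that scalar is $\Phi(-u)/\Phi(-1)$,
which is $1$ by (b).
\end{proof}

\section{Reduction to depth zero}\label{sec:reduction}

\subsection{The functor}
For $x\in\BB(G^0)$, $Z\in\fg^0_{x,0+}$ and $v\in\Lambda_x$, put
\[
\eta_x(e^{Z+v})=\psi(B(\Gamma,Z))\,\omega(v)|_{\cS_x}.
\]
This is a representation of $J_x$, by \eqref{eq:brackets} and Lemma
\ref{lem:exp}(b) with $\fl=\{X\in\fj_x^+:B(\Gamma,X)\in\fp\}$. It is the only
irreducible representation of $J_x$ on which $J_x^+$ acts by the character
$\psi(B(\Gamma,\log(\cdot)))$.

For $\pi\in\Rep(G)$, put $\pi_x=\Hom_{J_x}(\eta_x,\pi)$. An element $g\in G^0$
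maps $\pi_x$ to $\pi_{gx}$ by $\xi\mapsto\pi(g)\,\xi\,\omega(g)^{-1}$. By Lemma
\ref{lem:weil}(c), $G^0_{x,0+}$ acts on $\pi_x$ by $\theta$.

Let $y$ be near $x$. Extend $\eta_x$ to $G^0_{y,0+}J_x$ by
\begin{equation}\label{eq:kappa}
\kappa(uj)=\theta(u)\,\omega(u)\,\eta_x(j)
\qquad(u\in G^0_{y,0+},\ j\in J_x).
\end{equation}
The subgroup $J_y=G^0_{y,0+}(J_x\cap J_y)$ acts on $\cS_y\subset\cS_x$ by
$\eta_y$, and has index $[\Lambda_x:\Lambda_y]=d_x/d_y$. Since $\kappa$ is
irreducible,
\begin{equation}\label{eq:induced}
\kappa\cong\Ind_{J_y}^{G^0_{y,0+}J_x}\eta_y .
\end{equation}
By Frobenius reciprocity, restriction to $\cS_y$ identifies the
$\theta$-eigenspace of $G^0_{y,0+}$ in $\pi_x$ with $\pi_y$. Let
$\iota_{x,y}\colon\pi_y\to\pi_x$ be the resulting injection.

These injections are equivariant and transitive, because they invert
restriction maps. They are bijective when $x$ and $y$ lie in the same facet of
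$\BB(G^0)$. Facets are convex, so the $\pi_x$ with $x$ in a facet $\sigma$ are
canonically identified with one space $\pi_\sigma$. For
$\tau\subset\bar\sigma$, transitivity shows that the map
$\iota_{x,y}\colon\pi_\sigma\to\pi_\tau$ is locally constant in the pair
$(x,y)\in\tau\times\sigma$, hence independent of it.

We obtain a coefficient system as in Theorem \ref{thm:coef}. So there is a
functor $R_\Gamma\colon\Rep(G)\to\Rep(G^0)_\Gamma$ with natural equivariant
isomorphisms
\begin{equation}\label{eq:R}
(R_\Gamma\pi)_x\cong\pi_x\qquad(x\in\BB(G^0)).
\end{equation}

\subsection{Transition operators}
For any $y,z\in\BB(G^0)$ there are two natural maps $\pi_y\to\pi_z$. The first,
$t_{z,y}$, is the projection of $R_\Gamma\pi$ onto the $\theta$-eigenspace of
$G^0_{z,0+}$. The second is
\[
\tau_{z,y}(\xi)=\Av_{j\in J_z}\pi(j)\,\xi\,p_y\,\eta_z(j)^{-1}.
\]
The operator $p_y\colon\cS_z\to\cS_y$ commutes with $J_y\cap J_z$. It is
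nonzero, since $\tr(p_yp_z)>0$.

\begin{lem}\label{lem:transition}
We have $t_{z,y}=[\Lambda_y^+:\Lambda_y^+\cap\Lambda_z^+]\,\tau_{z,y}$.
\end{lem}

\begin{proof}
Suppose first that $y$ is near $x$. Then $t_{y,x}=\tau_{y,x}$, because
$J_y=G^0_{y,0+}(J_x\cap J_y)$. If $\xi\in\pi_y$ and
$\tilde\xi=\iota_{x,y}\xi$, then Schur's lemma gives
\[
\tau_{x,y}(\xi)=\tilde\xi\circ\Av_{j\in J_x}\eta_x(j)p_y\eta_x(j)^{-1}
=\frac{d_y}{d_x}\,\tilde\xi .
\]
As $d_x/d_y=[\Lambda_y^+:\Lambda_x^+]$, the lemma holds whenever one of the two
points is near the other.

It now suffices to show that $t$, $\tau$ and the index are each multiplicative
along a geodesic. Let $w\in[y,z]$, and choose an apartment of $G^0$ containing
$y$ and $z$. On each weight space of its split torus, the lattices attached to
$y$, $w$, $z$ form a monotone chain. This settles the index. It also gives
\[
J_w=(J_w\cap J_z)(J_w\cap J_y),\qquad p_yp_wp_z=p_yp_z .
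\]
The expression averaged in $\tau_{w,y}(\xi)$ is unchanged when $j$ is multiplied
on the right by an element of $J_w\cap J_y$. So we may average over
$J_w\cap J_z$ instead. That average is absorbed by the one defining
$\tau_{z,w}$, and we get $\tau_{z,w}\tau_{w,y}=\tau_{z,y}$. The same argument in
$G^0$ gives $t_{z,w}t_{w,y}=t_{z,y}$.
\end{proof}

\subsection{The equivalence}
Let $\Rep(G)_\Gamma$ be the full subcategory of representations that are
quotients of direct sums of the projective objects
$P_x=\cind_{J_x}^G\eta_x$, for $x\in\BB(G_\Gamma)$.

\begin{thm}\label{thm:equiv}
We have $\Rep(G)=\prod_{\Gamma\in\PP/G}\Rep(G)_\Gamma$. The functor $R_\Gamma$
is an equivalence $\Rep(G)_\Gamma\to\Rep(G_\Gamma)_\Gamma$, and it vanishes on
the other factors.
\end{thm}

\begin{proof}
By \cite[Theorem 7.12]{Fin}, every irreducible $\pi$ contains a Kim--Yu type,
built from twisted Levi subgroups $G^i$ and generic characters $\phi_i$. On
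$G^i_{0+}$, the character $\phi_i$ is $\psi(B(\Gamma_i,\log(\cdot)))$ with
$\Gamma_i$ central in $\fg^i$. By genericity, $\Gamma=\sum\Gamma_i$ is polar
with centralizer $G^0$. The type restricts on some $J_x^+$ to a multiple of
$\psi(B(\Gamma,\log(\cdot)))$, so $\pi_x\ne0$. Changing $\Gamma$ by an integral
element of the center of $\fg^0$ does not affect this, so we may take
$\Gamma\in\PP$. Hence the objects $P_x$, for all $\Gamma\in\PP$, generate
$\Rep(G)$.

Let $\Gamma,\Gamma'\in\PP$, and mark the objects attached to $\Gamma'$ with a
prime. Suppose that $g\in G$ intertwines $\eta_z$ and $\eta'_y$. Then the two
characters agree on $J_z^+\cap gJ'^{+}_yg^{-1}$, so $\Gamma+\fk_z$ meets
$g(\Gamma'+\fk'_y)$. By Lemma \ref{lem:hensel}, after changing $g$ within
$J_zgJ'_y$, the set $\Gamma+D_\Gamma$ meets $g(\Gamma'+D_{\Gamma'})$. By Lemma
\ref{lem:polar} and the choice of $\PP$, we get $g\Gamma'=\Gamma$. This proves
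the product decomposition and the vanishing. It also shows that
$\Hom_G(P_z,P_y)$ is supported on $J_zG^0J_y$.

Each such double coset supports only a line. To see this, replace $y$ by $gy$.
The space of maps $\cS_z\to\cS_y$ commuting with
$\omega(\Lambda_y\cap\Lambda_z)$ has dimension
\[
d_yd_z\,[\Lambda_y\cap\Lambda_z:\Lambda_y^+\cap\Lambda_z^+]^{-1}.
\]
This equals $1$, since $\Lambda_y\cap\Lambda_z$ is dual to
$\Lambda_y^++\Lambda_z^+$.

Put $P^0_x=\cind_{G^0_{x,0+}}^{G^0}\theta$. By \eqref{eq:R} and Yoneda's lemma,
we get maps
\begin{equation}\label{eq:homs}
\Hom_{G^0}(P^0_z,P^0_y)\longrightarrow\Hom_G(P_z,P_y)
\end{equation}
compatible with composition. The source is spanned by the operators
$t_{z,gy}\circ g$ with $g\in G^0$. By Lemma \ref{lem:transition}, such an
operator goes to a nonzero element supported on $J_zgJ_y$. So \eqref{eq:homs}
is surjective.

Let $f$ be a nonzero element of the source, viewed as a function on $G^0$. Then
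$f^**f$ is nonzero at $1$. Since $J_y\cap G^0=G^0_{y,0+}$, the image of $f^**f$
is also nonzero at $1$. So $f$ has nonzero image, and \eqref{eq:homs} is
bijective. The $P_x$ and the $P^0_x$ are finitely generated projective
generators of the two categories, so $R_\Gamma$ is an equivalence.
\end{proof}

Let $\pi$ have finite length and $s$ be $\varpi$-semisimple, with connected
centralizer $H$. For $\Gamma\in\fh$, write $T_\Gamma(\pi,s)=T(R_\Gamma\pi,s)$,
and let $\Ind$ be \eqref{eq:Ind} for the group $H$. By Theorem \ref{thm:equiv},
Theorem \ref{thm:main} is equivalent to the statement that
\begin{equation}\label{eq:main}
\Theta_\pi(se^Y)=\sum_{\Gamma\in(\PP\cap\fh)/H}\Phi_\Gamma(s)\,
\bigl(\Ind T_\Gamma(\pi,s)\bigr)^{\wedge}(Y)
\end{equation}
for all $\pi$ of finite length. The sum is finite.

\section{Characters at compact elements}\label{sec:compact}

In this section we prove \eqref{eq:main} when $se^Y$ is compact modulo the
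center. Put $L=\varpi^{X_*(A_G)}$ and $\bar G=G/L$. Both sides of
\eqref{eq:main} are additive in $\pi$ and compatible with unramified twists. So
we may assume that $\pi$ is an irreducible representation of $\bar G$.

The elements in question are the compact elements of $\bar G$. Their
decomposition $se^Y$ is the topological Jordan decomposition in $\bar G$, and
$s^n\in L$. Let $\Xi$ denote the right side of \eqref{eq:main}. It is a locally
constant class function on the compact regular semisimple elements of $\bar G$.

Suppose that $s$ normalizes a compact open pro-$p$ subgroup $K$, and let $K^s$
be its centralizer in $K$. Since $s$ acts with order prime to $p$, conjugation
is a measure-preserving bijection $K\times^{K^s}sK^s\to sK$. So for a
$K$-invariant function $\Psi$,
\begin{equation}\label{eq:descent}
\Av_{k\in K}\Psi(sk)=\Av_{k\in K^s}\Psi(sk),
\end{equation}
and one side converges absolutely if the other does. Every compact element lies
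in such a coset $sK$, with $K=G_{y,0+}$. Hence $\Xi$ is locally integrable.

\subsection{Test functions}
Choose the following data:
\begin{itemize}
\item $\Gamma\in\PP$, with centralizer $G^0$;
\item a $\varpi$-semisimple $s\in G^0$ with $s^n\in L$, whose connected
centralizers in $G$ and $G^0$ we denote by $H$ and $H^0$;
\item points $x,y\in\BB(H^0)$ with $y$ near $x$;
\item a class function $\rho$ on $H^0_{y,0+}/H^0_{x,0+}$.
\end{itemize}
Put $K=H^0_{y,0+}J_x$, and view $\rho$ as a function on $K/J_x$. With $\kappa$
as in \eqref{eq:kappa}, let $f$ be the function on $\bar G$ supported on $sK$
with
\[
f(sk)=\vol(K)^{-1}\rho(k)\,\overline{\tr(\omega(s)\kappa(k))}.
\]
We call such a function \emph{basic}. By Schur orthogonality on $J_x$, for every
admissible representation $\pi'$ of $\bar G$,
\begin{equation}\label{eq:basic}
\tr\pi'(f)=\Av_{u\in H^0_{y,0+}}\rho(u)\,\theta(u)^{-1}\tr(su\mid\pi'_x).
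\end{equation}

\begin{prop}\label{prop:span}
Let $f_0\in C_c^\infty(\bar G)$ be supported on the compact elements. Then some
linear combination of basic functions has the same regular semisimple orbital
integrals as $f_0$.
\end{prop}

\begin{proof}
Kazhdan's density theorem \cite[Theorem 0]{Kaz} passes to $\bar G$ by twisting
with unramified characters. So it suffices to match traces on all irreducible
representations $\pi'$ of $\bar G$.

We may assume that $f_0$ is supported in a compact open subgroup. Averaging
under conjugation, we may assume that it is a multiple of an irreducible
character of that subgroup. Then, up to a constant,
$\tr\pi'(f_0)=\dim\Hom(Q,\pi')$ for a finitely generated projective
representation $Q$. Such a $Q$ has finitely many nonzero components in Theorem
\ref{thm:equiv}. A basic function attached to $\Gamma$ has trace zero on the
other factors. So we may fix $\Gamma$ and consider only
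$\pi'\in\Rep(G)_\Gamma$.

The equivalence $R_\Gamma$ respects the action of $L$. So our functional is
$\dim\Hom(Q^0,R_\Gamma\pi')$, for a finitely generated projective
representation $Q^0$ of $\bar G^0=G^0/L$. The quotient of $\bar G^0$ by the
compact group $A_G/L$ is the reductive group $G^0/A_G$. By Theorem
\ref{thm:K0}, the functional has the form $\tr(R_\Gamma\pi')(f^0)$, where $f^0$
is a sum of functions supported in compact open subgroups of $\bar G^0$.

Consider the functionals
\[
\pi'\longmapsto\tr(g\mid\pi'_x),
\qquad x\in\BB(G^0),\quad g\in G^0\cap G_{[x]}.
\]
They span a finite-dimensional space, since there are finitely many orbits of
facets and each group $(G^0\cap G_{[x]})/LG^0_{x,0+}$ is finite. By
\eqref{eq:MS} and \eqref{eq:R}, our functional vanishes on every virtual
representation on which all of these vanish. So it lies in their span.

Finally, let $g=su$ be the topological Jordan decomposition in $\bar G^0$ of
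such a $g$. Then $x\in\BB(H^0)$, and $u$ is a topologically unipotent element
of $H^0_{x,0}$. So $u\in H^0_{y,0+}$ for some $y\in\BB(H^0)$ near $x$. Thus
$\tr(g\mid\pi'_x)$ has the form \eqref{eq:basic}.
\end{proof}

\subsection{Evaluation on basic functions}

\begin{prop}\label{prop:eval}
If $f$ is basic, then $\int f\,\Xi=\tr\pi(f)$.
\end{prop}

\begin{proof}
Keep the notation used to define $f$. A superscript $H$ marks the objects
attached to $(H,\Gamma)$, whose symplectic space is $V^s$. We have
$K^s=H^0_{y,0+}J_x^H$, and $V=V^s\oplus V_s$ with $V_s=(s-1)V$. The lattices and
$\cS_x$ decompose accordingly. For $u\in H^0_{y,0+}$, Lemma
\ref{lem:weil}(a,b) shows that $\omega(su)$ has trace $\Phi_\Gamma(s)$ on the
factor of $\cS_x$ belonging to $V_s$. Hence
\[
\tr(\omega(s)\kappa(k))=\Phi_\Gamma(s)\tr\kappa^H(k)\qquad(k\in K^s).
\]
Apply \eqref{eq:descent}, and then \eqref{eq:induced} for $H$. This gives
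\[
\int f\,\Xi=\overline{\Phi_\Gamma(s)}\,
\Av_{k\in J_y^H}\rho(k)\,\overline{\tr\eta_y^H(k)}\;\Xi(sk).
\]

Write $k=e^{Z+v}$ with $Z\in\fh^0_{y,0+}$ and $v\in\Lambda_y^H$, and put
$d=d_y^H$. The trace of $\eta_y^H(k)$ is $d\,\psi(B(\Gamma,Z))$ if
$v\in\Lambda_y^{H,+}$, and is zero otherwise. Also $\rho(k)=\rho(e^Z)$, and we
may expand
\[
\rho(e^Z)=\sum_{X\in\fh^0_{x,0}/\fh^0_{y,0}}\rho_X\,\psi(-B(X,Z)).
\]
Since $\fj_y^{H,+}$ has index $d^2$ in $\fj_y^H$, we obtain
\[
\int f\,\Xi=\overline{\Phi_\Gamma(s)}\,d^{-1}\sum_X\rho_X
\Av_{Y\in\fj_y^{H,+}}\psi(-B(\Gamma+X,Y))\,\Xi(se^Y).
\]

Now insert the definition of $\Xi$. The term indexed by $\Gamma'$ contributes
\[
\Phi_{\Gamma'}(s)\,\bigl(\Ind T_{\Gamma'}(\pi,s)\bigr)(\Gamma+X+\fk_y^H)
\]
to the last average. By Lemma \ref{lem:hensel}, the coset $\Gamma+X+\fk_y^H$
lies in $H(\Gamma+D_\Gamma)$. So by Lemma \ref{lem:polar} the term vanishes
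unless $\Gamma'$ is $H$-conjugate to $\Gamma$. For $\Gamma'=\Gamma$, Lemma
\ref{lem:hensel} evaluates it as
$\Phi_\Gamma(s)\,d\;T_\Gamma(\pi,s)(\Gamma+X+\fh^0_{y,0})$.

We have $|\Phi_\Gamma(s)|=1$, because the eigenvalues of $s-1$ on $V_s$ are
units. Therefore
\begin{align*}
\int f\,\Xi
&=\sum_X\rho_X\,T_\Gamma(\pi,s)(\Gamma+X+\fh^0_{y,0})\\
&=\Av_{u\in H^0_{y,0+}}\rho(u)\,\theta(u)^{-1}\,\Theta_{R_\Gamma\pi}(su),
\end{align*}
the second equality by Theorem \ref{thm:AK}. Apply \eqref{eq:descent} in $G^0$
to the group $H^0_{y,0+}G^0_{x,0+}$. It shows that the last expression is
unchanged when $\Theta_{R_\Gamma\pi}(su)$ is replaced by
$\tr(su\mid(R_\Gamma\pi)_x)$. By \eqref{eq:R} and \eqref{eq:basic}, it equals
$\tr\pi(f)$.
\end{proof}

By Propositions \ref{prop:span} and \ref{prop:eval} and the Weyl integration
formula, $\Theta_\pi$ and $\Xi$ define the same distribution on the compact
elements of $\bar G$. Both are locally constant on the regular set, so they
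agree there. This proves \eqref{eq:main} for elements that are compact modulo
the center.

\section{Characters at arbitrary elements}

Let $s^n=\lambda(\varpi)$, and let $M$ and $N$ be as in \eqref{eq:Cas}, with
$\bar N$ opposite to $N$. For $\Gamma\in\PP\cap\fm$, put
\[
M^0=M\cap G^0,\qquad N^0=N\cap G^0,\qquad V'=V\cap(\fn\oplus\bar\fn).
\]
Let $R^M_\Gamma$ be our functor for the group $M$. Let $\mathcal{X}$ be the set
of $m\in M^0$ such that $m^n\lambda(\varpi)^{-1}$ lies in a compact subgroup.
It is open and invariant under conjugation.

\begin{prop}\label{prop:jacquet}
If $\pi$ has finite length, then for regular $m\in\mathcal{X}$,
\[
\Theta_{R^M_\Gamma(\pi_N)}(m)
=\Phi(m\mid V')\,\Theta_{(R_\Gamma\pi)_{N^0}}(m).
\]
\end{prop}

\begin{proof}
Write $\pi^0=R_\Gamma\pi$ and $\Phi'=\Phi(m\mid V')$. By \eqref{eq:MS}, it is
enough to prove that
\begin{equation}\label{eq:jac}
\tr(m\mid(\pi_N)_y)=\Phi'\,\tr(m\mid(\pi^0_{N^0})_y)
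\end{equation}
whenever $m\in\mathcal{X}$ and $y\in\BB(M^0)$ lies over the barycenter of a
facet that $m$ preserves. Then $my$ is a translate of $y$ along $\lambda$, and
$m$ contracts $J_y\cap N$ and expands $J_y\cap\bar N$.

Moving $y$ along $\lambda$ does not change \eqref{eq:jac}. So we may assume that
$\Lambda_y\cap V'=\Lambda_y^+\cap V'$. Then $\eta_y$ is trivial on $J_y\cap N$
and on $J_y\cap\bar N$. Moreover $\cS_y=\cS_y^M\otimes\mathbb{C}\ell$, for a
unit vector $\ell$ in the Heisenberg representation of $V'$. The operator $C_m$
preserves $\Lambda_y^+\cap V'$. So Lemma \ref{lem:weil}(a) shows that the
diagonal matrix coefficient of $\omega(m)$ at $\ell$ is $\Phi'$.

Let $q\colon\pi_y\to(\pi_N)_y$ send $\xi$ to the composite of
$\xi(\,\cdot\otimes\ell)$ with the projection $\pi\to\pi_N$. Put
$S=\tau_{y,my}\circ m$, an endomorphism of $\pi_y$. Since
$J_y=(J_y\cap N)(J_y\cap J_{my})$,
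\[
S\xi=\Av_{u\in J_y\cap N}\pi(um)\,\xi\,p_y\,\omega(m)^{-1}.
\]
It follows that $q\circ S=\overline{\Phi'}\,m\circ q$.

We now use Jacquet's argument. The map $S^k\xi$ factors through the average of
$\pi(m^k)\xi$ over $J_y\cap N$. So a power of $S$ kills $\ker q$. Given
$\zeta\in(\pi_N)_y$, lift it to a $J_y^M$-map $\cS_y^M\to\pi$. For large $k$,
the translate of this lift by $m^k$ has image fixed by $J_y\cap\bar N$.
Averaging it over $J_y\cap N$ gives an element of $\pi_y$ with image
$m^k\zeta$. As $(\pi_N)_y$ is finite-dimensional, $q$ is surjective. Hence
\[
\tr S=\overline{\Phi'}\,\tr(m\mid(\pi_N)_y).
\]
The same argument in $G^0$ gives
$\tr(t_{y,my}\circ m)=\tr(m\mid(\pi^0_{N^0})_y)$.

Finally, Lemma \ref{lem:transition} says that $t_{y,my}\circ m$ is $S$
multiplied by
\[
[\Lambda_{my}^+:\Lambda_{my}^+\cap\Lambda_y^+]
=|\det(m\mid V\cap\bar\fn)|=|\det(m-1\mid V')|=|\Phi'|^{-2}.
\]
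This proves \eqref{eq:jac}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $H\subset M$, and $se^Y$ is compact modulo the center of $M$. By
\eqref{eq:Cas}, and \S\ref{sec:compact} applied to $M$ and $\pi_N$,
\[
\Theta_\pi(se^Y)=\sum_{\Gamma\in(\PP\cap\fh)/H}\Phi^M_\Gamma(s)\,
\bigl(\Ind T(R^M_\Gamma(\pi_N),s)\bigr)^{\wedge}(Y).
\]
Fix $\Gamma$. For $Z\in\fh^0_{0+}$ we have $se^Z\in\mathcal{X}$, and
$\Phi(se^Z\mid V')=\Phi(s\mid V')$ by Lemma \ref{lem:weil}(b). So Proposition
\ref{prop:jacquet}, together with \eqref{eq:Cas} for $G^0$, gives
\[
T(R^M_\Gamma(\pi_N),s)=\Phi(s\mid V')\,T_\Gamma(\pi,s).
\]
Since $\Phi^M_\Gamma(s)\Phi(s\mid V')=\Phi_\Gamma(s)$, this is \eqref{eq:main}.
\end{proof}

\section{Consequences for stability}

\subsection{Review of transfer for Lie algebras}
Let $(H_i)$ be a finite family of inner twists of one group. Transport $B$ to
each $\fh_i$, and use it to normalize all measures. Call a family $(T_i)$ of
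invariant distributions on the $\fh_i$ \emph{matched} if $\sum T_i(f_i)=0$
whenever the stable orbital integrals of the $f_i$ add up to zero at every
regular semisimple stable class. We use three known facts.

\begin{enumerate}[(M1)]
\item Suppose that the $T_i$ are locally integrable functions, locally constant
on the regular semisimple set. Then they are matched if and only if they take
equal values at stably conjugate regular elements. This follows from the Weyl
integration formula.
\item The number $e(H_i)\gamma_\psi(\fh_i)$ does not depend on $i$
\cite[\S4]{Kal}.
\item The family $(T_i)$ is matched if and only if $(e(H_i)\hat T_i)$ is. This
is Waldspurger's theorem \cite{Wal} that transfer to the quasi-split inner form
exists and commutes with the Fourier transform up to a ratio of Weil indices,
combined with (M2).
\end{enumerate}

\subsection{Stability}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
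Write $\gamma=se^Y$ and $\gamma'=s'e^{Y'}$, and let $H$ and $H'$ be the
connected centralizers of $s$ and $s'$. An element of $G(\bar F)$ carrying
$\gamma$ to $\gamma'$ carries $(s,Y)$ to $(s',Y')$. It defines an inner twist
$H\to H'$, under which $Y$ and $Y'$ are stably conjugate.

Group the terms of \eqref{eq:main} for $\gamma$ and $\gamma'$ according to the
$H(\bar F)$-orbit of $\Gamma$. It suffices to treat one such orbit. Let
$(\Gamma_i)_{i\in I}$ and $(\Gamma_i)_{i\in I'}$ represent its rational
conjugacy classes in $\fh$ and in $\fh'$. For $i\in I\sqcup I'$, write $G_i$,
$H_i$, $s_i$ for the corresponding ambient groups and element. Write $G_i^0$
and $H_i^0$ for the centralizers of $\Gamma_i$, and $T_i$ for the distribution
on $\fh_i^0$ occurring in \eqref{eq:main}. The pairs $(s_i,\Gamma_i)$ are
conjugate over $\bar F$, and the $H_i^0$ are inner twists of one another.

\emph{Step 1: the distributions in depth zero.}
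By hypothesis, the functions $e(G_i^0)\hat T_i$ agree at stably conjugate
regular elements $Z$ of the sets $(\fh^0_i)_{0+}$. Indeed, this is clear when
$s_ie^Z$ is strongly regular, and it follows in general by local constancy.
Each $\hat T_i(Z)$ is $\psi(B(\Gamma_i,Z))$ times a finite sum of functions that
are homogeneous under scaling by squares. So the agreement holds at all stably
conjugate regular elements. By (M1) and (M3), the family
\[
T_i^*=e(G_i^0)\,e(H_i^0)\,T_i
\]
is matched.

\emph{Step 2: induction.}
We claim that the pair of distributions
\[
\sum_{i\in I}\Ind T_i^*\ \text{ on }\fh,
\qquad
\sum_{i\in I'}\Ind T_i^*\ \text{ on }\fh'
\]
is matched. Let $f$ and $f'$ be test functions on $\fh$ and $\fh'$ whose stable
orbital integrals add up to zero. Write $D_i$ for the set of integral elements
of $\fh_i^0$. The map $H_i\times^{H_i^0}(\Gamma_i+D_i)\to\fh_i$ is an open and
closed embedding. So for $i\in I$ there is a test function $f_i$, supported in
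$\Gamma_i+D_i$, such that $(\Ind T)(f)=T(f_i)$ for every invariant $T$ supported
there. Define $f_i$ for $i\in I'$ from $f'$ in the same way.

At regular elements of $\Gamma_i+D_i$, the orbital integrals of $f_i$ are those
of $f$ or $f'$, multiplied by a constant. This constant is a power of
$|\det(\ad\Gamma_i\mid\fh_i/\fh_i^0)|$, so it is independent of $i$.

Let $X\in\Gamma_j+D_j$ be regular semisimple, and let $hX$, with
$h\in H(\bar F)$, be a rational point of $\fh$ or $\fh'$. By Lemma
\ref{lem:polar}(b), whose proof is valid over $\bar F$, the element $h\Gamma_j$
is determined by $hX$. So it is rational, and is rationally conjugate to
exactly one $\Gamma_i$. Thus the rational classes in $\fh$ and $\fh'$ that are
stably conjugate to $X$ correspond bijectively to the rational classes in the
various $\fh_i^0$ that are stably conjugate to $X$. It follows that the stable
orbital integrals of the $f_i$ add up to zero. Step 1 now gives the claim.

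By (M3) and (M1), we conclude that
\begin{equation}\label{eq:matched}
e(H)\sum_{i\in I}(\Ind T_i^*)^{\wedge}(Y)
=e(H')\sum_{i\in I'}(\Ind T_i^*)^{\wedge}(Y').
\end{equation}

\emph{Step 3: signs.}
Put $V_i=(s_i-1)[\Gamma_i,\fg_i]$. In the formula \eqref{eq:Phi} for
$\Phi_{\Gamma_i}(s_i)$, the two determinants depend only on the geometric
conjugacy class of $(s_i,\Gamma_i)$. The remaining factor is the inverse of
\[
\gamma_\psi(V_i)=
\frac{\gamma_\psi(\fg_i)\,\gamma_\psi(\fh_i^0)}
{\gamma_\psi(\fg_i^0)\,\gamma_\psi(\fh_i)} .
\]
By (M2), there is a constant $b$, independent of $i$, such that
\[
\Phi_{\Gamma_i}(s_i)=b\,e(G_i)\,e(H_i)\,e(G_i^0)\,e(H_i^0).
\]
Thus $b$ times \eqref{eq:matched} says that our orbit contributes equally to
$e(G)\Theta_\pi(\gamma)$ and to $e(G')\Theta_{\pi'}(\gamma')$.
\end{proof}

The torus $G_\Gamma/G_{\Gamma,\mathrm{der}}$ is canonically the same for all
$\Gamma\in\cC\cap\fg$. Fix a character $\phi$ of its $F$-points that induces
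$\theta$, and view it as a character $\phi_\Gamma$ of each $G_\Gamma$. Let
$\mathrm{St}_\Gamma$ be the Steinberg representation of $G_\Gamma$.

\begin{cor}\label{cor:packets}
The virtual representations
\[
\sum_{\Gamma\in(\cC\cap\fg)/G}
R_\Gamma^{-1}(\phi_\Gamma\otimes\mathrm{St}_\Gamma)
\qquad\text{and}\qquad
\sum_{\Gamma\in(\cC\cap\fg)/G}e(G_\Gamma)\,R_\Gamma^{-1}(\phi_\Gamma)
\]
have stable characters. Moreover, the irreducible representation
$R_\Gamma^{-1}(\phi_\Gamma)$ has character
\[
se^Y\longmapsto\sum_{\Gamma'}\Phi_{\Gamma'}(s)\,\phi_{\Gamma'}(s)\,
\hat\mu^H_{\Gamma'}(Y),
\]
with $\Gamma'$ as in Theorem \ref{thm:main}.
\end{cor}

\begin{proof}
Constant functions on inner forms are transfers of one another. So are
Steinberg characters, once they are multiplied by the Kottwitz sign. Hence
Theorem \ref{thm:stable} applies to both sums. For the last claim,
$T(\phi_\Gamma,s)$ is $\phi_\Gamma(s)$ times the point mass at $\Gamma$.
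\end{proof}

The second sum is analogous to the stable combination in an Adams--Johnson
packet of a real group.

\subsection{Generic representations}
For supercuspidal representations, a statement of the following kind is used in
\cite[\S6]{AM}, where it is attributed to unpublished work of DeBacker and
Tsai.

\begin{cor}
Let $G$ be quasi-split and let $\pi\in\Rep(G)_\Gamma$ be irreducible and
generic. Then $G_\Gamma$ is quasi-split and $R_\Gamma\pi$ is generic.
\end{cor}

\begin{proof}
By \cite{MW}, an irreducible representation is generic exactly when a regular
nilpotent orbit occurs in its local character expansion. Suppose that no
regular nilpotent orbit of $\fg_\Gamma$ occurs for $R_\Gamma\pi$. Then
$T=\Ind T_\Gamma(\pi,1)$ is supported on non-regular elements, and
$\Theta_\pi(e^Y)=\hat T(Y)$ near $0$ by Theorem \ref{thm:main}.

Let $X$ be a regular nilpotent element of $\fg$. Choose a lattice $\fl$ so small
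that $X+\fl$ consists of regular elements and meets only one nilpotent orbit.
For $|t|$ large, the local character expansion of $\pi$ shows that
$T(t^2(X+\fl))$ is a nonzero multiple of the coefficient of that orbit. But
$T(t^2(X+\fl))=0$. So $\pi$ is not generic.
\end{proof}

\begin{thebibliography}{AFMO}

\bibitem[AFMO]{AFMO} J.~Adler, J.~Fintzen, M.~Mishra and K.~Ohara,
\emph{Reduction to depth zero for tame $p$-adic groups via Hecke algebra
isomorphisms}, arXiv:2408.07805.

\bibitem[AK]{AK} J.~Adler and J.~Korman, \emph{The local character expansion
near a tame, semisimple element}, Amer. J. Math. 129 (2007).

\bibitem[AM]{AM} J.~Adler and M.~Mishra, \emph{Regular Bernstein blocks},
J. Reine Angew. Math. 775 (2021).

\bibitem[AS]{AS} J.~Adler and L.~Spice, \emph{Supercuspidal characters of
reductive $p$-adic groups}, Amer. J. Math. 131 (2009).

\bibitem[BL]{BL} A.~Bartels and W.~L\"uck, \emph{Recipes to compute the
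algebraic $K$-theory of Hecke algebras of reductive $p$-adic groups},
Algebr. Geom. Topol. 25 (2025).

\bibitem[Cas]{Cas} W.~Casselman, \emph{Characters and Jacquet modules},
Math. Ann. 230 (1977).

\bibitem[Dat]{Dat} J.-F.~Dat, \emph{On the $K_0$ of a $p$-adic group},
Invent. Math. 140 (2000).

\bibitem[DF]{DF} J.-F.~Dat and J.~Fintzen, \emph{Parametrization and reduction
to depth zero of $\overline{\mathbb{Z}}[\frac1p]$-blocks of tame $p$-adic
groups}, arXiv:2602.12333.

\bibitem[DeB]{DeB} S.~DeBacker, \emph{Homogeneity results for invariant
distributions of a reductive $p$-adic group}, Ann. Sci. \'Ecole Norm. Sup. 35
(2002).

\bibitem[DR]{DR} S.~DeBacker and M.~Reeder, \emph{Depth-zero supercuspidal
$L$-packets and their stability}, Ann. of Math. 169 (2009).

\bibitem[DS]{DS} S.~DeBacker and L.~Spice, \emph{Stability of character sums
for positive-depth, supercuspidal representations}, J. Reine Angew. Math. 742
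(2018).

\bibitem[Duf]{Duf} M.~Duflo, \emph{Construction de repr\'esentations unitaires
d'un groupe de Lie}, in Harmonic analysis and group representations, Liguori,
1982.

\bibitem[Fin]{Fin} J.~Fintzen, \emph{Types for tame $p$-adic groups},
Ann. of Math. 193 (2021).

\bibitem[FK]{FK} J.~Fintzen and T.~Kaletha, \emph{Supercuspidal representations
and types via double covers and the Fourier--Weil representation},
arXiv:2611.31396.

\bibitem[FKS]{FKS} J.~Fintzen, T.~Kaletha and L.~Spice, \emph{A twisted Yu
construction, Harish-Chandra characters, and endoscopy}, Duke Math. J. 172
(2023).

\bibitem[HC]{HC} Harish-Chandra, \emph{Admissible invariant distributions on
reductive $p$-adic groups}, Univ. Lecture Ser. 16, Amer. Math. Soc., 1999.

\bibitem[How]{Howe} R.~Howe, \emph{On the character of Weil's representation},
Trans. Amer. Math. Soc. 177 (1973).

\bibitem[Kal]{Kal} T.~Kaletha, \emph{Epipelagic $L$-packets and rectifying
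characters}, Invent. Math. 202 (2015).

\bibitem[Kaz]{Kaz} D.~Kazhdan, \emph{Cuspidal geometry of $p$-adic groups},
J. Analyse Math. 47 (1986).

\bibitem[KM]{KM} J.-L.~Kim and F.~Murnaghan, \emph{K-types and
$\Gamma$-asymptotic expansions}, J. Reine Angew. Math. 592 (2006).

\bibitem[Kud]{Kud} S.~Kudla, \emph{Splitting metaplectic covers of dual
reductive pairs}, Israel J. Math. 87 (1994).

\bibitem[Lan]{Lan} T.~Lanard, \emph{Equivalence of categories between
coefficient systems and systems of idempotents}, Represent. Theory 25 (2021).

\bibitem[MS]{MS} R.~Meyer and M.~Solleveld, \emph{Resolutions for
representations of reductive $p$-adic groups via their buildings},
J. Reine Angew. Math. 647 (2010).

\bibitem[MW]{MW} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Mod\`eles de
Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. 196 (1987).

\bibitem[Sp1]{Sp1} L.~Spice, \emph{Explicit asymptotic expansions for tame
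supercuspidal characters}, Compos. Math. 154 (2018).

\bibitem[Sp2]{Sp2} L.~Spice, \emph{Explicit asymptotic expansions in $p$-adic
harmonic analysis II}, arXiv:2108.12935.

\bibitem[Tho]{Tho} T.~Thomas, \emph{Weil representation and transfer factor},
Algebra Number Theory 7 (2013).

\bibitem[Wal]{Wal} J.-L.~Waldspurger, \emph{Le lemme fondamental implique le
transfert}, Compositio Math. 105 (1997).

\bibitem[Wei]{Weil} A.~Weil, \emph{Sur certains groupes d'op\'erateurs
unitaires}, Acta Math. 111 (1964).

\bibitem[Yu]{Yu} J.-K.~Yu, \emph{Construction of tame supercuspidal
representations}, J. Amer. Math. Soc. 14 (2001).

\end{thebibliography}

\end{document}
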